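\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\red}{sp}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\M{\mathbb{M}}
\def\cO{\mathcal{O}}
\def\sA{\mathscr{A}}
\def\sL{\mathscr{L}}
\def\sY{\mathscr{Y}}
\def\Fl{\mathscr{F}\ell}
\def\spl{\mathrm{spl}}
\def\ov{\overline}

\begin{document}

\title[Smooth models of Shimura varieties with arbitrary level]{Smooth integral models of PEL-type Shimura varieties with arbitrary level}
\author{Claude}
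\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\geq 11$, we determine all PEL-type Shimura varieties of type A or C which acquire, over a finite extension of $\Q_p$, a smooth integral model carrying the universal abelian schemes. No condition is imposed on the ramification of the group or on the level at $p$. Besides splitting models there is exactly one further family: Picard modular surfaces at a ramified prime, with a level which is not parahoric. As an application, we find compact unitary Shimura varieties whose cohomology is potentially unramified, but which have no smooth projective model over any finite extension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the question of which Shimura varieties have \emph{potentially good reduction}. We allow an arbitrary open compact subgroup at $p$ as the level, and an arbitrarily ramified extension of the base.\\

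For PEL data, three sources of smooth models are known. Kottwitz \cite{Kot} treated unramified groups with hyperspecial level. The splitting models of Pappas-Rapoport \cite{PR05} are smooth for Weil restrictions of unramified groups with maximal hyperspecial level, cf.\ Bijakowski-Hernandez \cite{BH} and Shen-Zheng \cite{SZ}. Finally, there is the exotic good reduction of ramified unitary groups of signature $(1,n-1)$, found by Pappas-Rapoport \cite{PR09} and Richarz \cite{Arz}. On smooth splitting models, Shen and Zheng obtained $F$-zips, Ekedahl-Oort strata, Hasse invariants and Galois representations for torsion classes. Smoothness is what makes their theory work, and they had to exclude ramified unitary groups. One would like to know whether better models exist there, or anywhere else.

The closest result is due to He-Pappas-Rapoport \cite{HPR}. They classified the smooth \emph{canonical local models}, for parahoric level and tamely ramified groups without ramified restriction of scalars. They also raised the question whether \emph{some} smooth model exists for a given level, and regarded it as inaccessible beyond modular curves. The two questions have different answers, since splitting models resolve singular canonical models. For other kinds of models with parahoric or slightly deeper level, see the recent works \cite{YZZ,PR26}.\\

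Fix a simple PEL datum of type A or C with group $G$, and an odd prime $p$. Let $K=K_pK^p$ with $K^p$ sufficiently small, and let $X_K$ be the rational moduli space, assumed of dimension $d>0$. The group $K_p$ stabilizes some self-dual multichain of lattices $\sL$. Let $\sA_{\sL}$ be the flat Rapoport-Zink model attached to $\sL$.

\begin{definition}\label{def smooth}
A \emph{smooth model} of $X_K$ is a smooth algebraic space $\sY$ over $\cO_L$, for some finite extension $L|\Q_p$, with generic fiber $X_{K,L}$, such that for some $K_p$-stable $\sL$ the natural map extends to a proper morphism $\sY\to\sA_{\sL}\otimes\cO_L$ which is projective \'etale locally on the target.
\end{definition}

Thus we ask that the universal chain of abelian schemes extend to $\sY$, as it must for the constructions of \cite{SZ}. We require no Hecke action and no local model diagram.

Write $G^{\mathrm{der}}_{\Q_p}=\prod_iH_i$, with $H_i=\Res_{F_i|\Q_p}H'_i$ and $H'_i$ absolutely simple. A \emph{leg} of $H_i$ is an embedding $F_i\to\ov\Q_p$ at which the Hodge cocharacter is not central. Legs correspond to the non-compact real factors. Call $i$ \emph{active} if $H_i$ has a leg, and let $H^+$ be the product of the active factors.

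\begin{theorem}\label{thm main}
Let $p\geq 11$. Then $X_K$ has a smooth model if and only if one of the following holds.
\begin{enumerate}
\item $K_p\cap H^+(\Q_p)=\prod_iK_i$, where for each active $i$, either
\begin{enumerate}
\item $K_i$ is a hyperspecial subgroup of $H'_i(F_i)$, or
\item $H_i'$ is a ramified group $\SU_n$ with $n\geq3$, $K_i$ is the stabilizer of a $\pi$-modular ($n$ even) or almost $\pi$-modular ($n$ odd) lattice, and every leg of $H_i$ has signature $(1,n-1)$ or $(n-1,1)$.
\end{enumerate}
\item $d=2$, $H^+$ is the Weil restriction of a ramified group $\SU_3$, and $K_p\cap H^+(\Q_p)$ is the subgroup of index two in the stabilizer of a self-dual lattice cut out by the spinor norm.
\end{enumerate}
The smooth models in (1) and (2) exist for every odd $p$.
\end{theorem}

The models in (1) are splitting models, and their existence follows easily from known results. What is new is case (2), and the assertion that the list is complete. In case (2) the level is \emph{not parahoric}. The surface with the larger, parahoric level has no smooth model, so good reduction appears only after passing to a double cover.

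For compact Shimura varieties we can often drop the condition on abelian schemes.

\begin{theorem}[Theorem \ref{thm dominate} and Corollary \ref{cor NOS}]\label{thm intro 2}
Suppose that $X_K$ is proper, and that $K_p$ fixes a very special vertex in the building of $H^+$. Then every smooth projective $\cO_L$-scheme with generic fiber $X_{K,L}$ is a smooth model. In particular, there are compact unitary Shimura varieties whose $\ell$-adic cohomology is potentially unramified at $p$, but which have no smooth projective model over any $\cO_L$.
\end{theorem}

We do not treat type D or non-PEL data, nor the necessity for $p\leq7$. Outside the setting of Theorem \ref{thm intro 2}, we say nothing about models over which the abelian schemes fail to extend.\\

Let us explain the proof of necessity. First, a smooth model makes the nearby cycles of $\sA_{\sL}$ pure. After taking convolution powers, an argument of Zhu \cite{Zhu} and Richarz \cite{Ric} shows that $\sL$ is very special.

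Next we show that $K_p$ cannot be much smaller than the stabilizer of $\sL$. By Zariski-Nagata purity, the local monodromy of the tower at $p$ is generated by the inertia groups of the components of the special fiber, and these are unipotent. We combine this with the Hodge-Tate period map and the connectedness theorem of Gleason-Lim-Xu \cite{GLX}. It follows that $K_p$ acts transitively on many rank one flag varieties. Group theory then determines $K_p\cap H_i(\Q_p)$, up to index two in one case.

It remains to decide which local models, or double covers of them, have a simultaneous resolution. For the local models we compute the relative divisor classes. For the double covers we use $p$-adic integration as in \cite{Bat}: on a smooth model, normalized volumes do not change under totally ramified extensions. Only Picard-type factors survive, and a global monodromy argument shows that such a factor tolerates no other leg.\\

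Section 2 collects facts on integral models and the period map. Sections 3, 4 and 5 contain the three steps above. In section 6 we study Picard-type factors and finish the proof of Theorem \ref{thm main}. Theorem \ref{thm intro 2} is proved in section 7.

\section{Integral models of PEL-type Shimura varieties}

Let $C=\mathbb{C}_p$, with residue field $k$, and let $\ell\neq p$ be a prime. The finite extension $L|\Q_p$ will be enlarged freely; smooth models are stable under this. In particular we may assume that any given normal model has geometrically reduced special fiber.

\subsection{Parahoric data}
The PEL datum includes an involution-stable order which is maximal at $p$, as in \cite{RZ}. The group $G^{\mathrm{der}}$ is simply connected and $\Q$-simple. Let $K_{\sL}\subset G(\Q_p)$ be the stabilizer of $\sL$. Then $J_i=K_{\sL}\cap H_i(\Q_p)$ is a parahoric subgroup. Every open compact subgroup lies in some $K_\sL$, since for odd $p$ the facets of the building are described by self-dual multichains.

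We call $\sL$ \emph{very special} if each active $J_i$ fixes a vertex which is special over the maximal unramified extension. In this case $H^+$ is quasi-split (\cite{Zhu}, section 6), and each active factor has one of three types.
\begin{itemize}
\item \emph{Hyperspecial}: $H'_i$ is unramified and $J_i$ is hyperspecial.
\item \emph{Symplectic}: $H'_i$ is a ramified $\SU_n$, $n\ge3$, and the lattice is $\pi$-modular or almost $\pi$-modular. The reductive quotient is a symplectic group.
\item \emph{Orthogonal}: $H'_i$ is a ramified $\SU_{2m+1}$ and the lattice is self-dual. The reductive quotient is $\SO_{2m+1}$.
\end{itemize}
Let $J_i^\natural\subset J_i$ be the subgroup generated by the pro-$p$ Sylow subgroups. It equals $J_i$ in the first two cases. In the third it is the kernel of the spinor norm on the reductive quotient, of index two.

\subsection{Local models and splitting models}
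Let $\sA=\sA_{\sL}$ be the flat closure of $X_{K_\sL K^p}$ in the moduli space of \cite{RZ}, and let $\M$ be its flat local model, both taken over $\cO_L$. We use the following facts, for which see \cite{PR05,PZ,Lev,HR}.

(M1) There is a local model diagram relating $\sA$ and $\M$. It reaches every point of $\M_k$. Indeed, the basic locus is non-empty \cite{KMS} and meets the minimal Kottwitz-Rapoport stratum, cf.\ \cite{HZ} and the appendix of \cite{SZ}.

(M2) We have $\M=\prod_j\M_j$, where $j$ runs over the embeddings of the maximal unramified subfields of the $F_i$. The generic fiber is a product of minuscule flag varieties indexed by the legs $\tau$. Each $\M_j$ is a Schubert variety in a Beilinson-Drinfeld Grassmannian, whose special fiber is the partial affine flag variety of type $J_i$. The scheme $\M$ is normal with reduced special fiber. If $\sL$ is very special, then $\M_k$ is a normal Schubert variety.

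(M3) Each leg $\tau$ has its own local model $\M_\tau$, attached to $H'_i$. For each ordering of the legs, the splitting model $\M^\spl\to\M$ is the convolution of the $\M_\tau$, and is \'etale locally isomorphic to their product. It is equivariant for the automorphism group of $\sL$, and so defines a projective morphism $\sA^\spl\to\sA$. If $\sL$ is very special, then $\M^\spl$ is normal with irreducible special fiber, and $\M^\spl\to\M$ is an isomorphism over the generic fiber and over the open Schubert cell.

(M4) At a very special vertex, $\M_\tau$ is smooth if and only if the type is hyperspecial, or the type is symplectic and the signature is $(1,n-1)$ or $(n-1,1)$. This is \cite{HPR}, Theorem 1.2.

Let $\delta_\tau$ be the determinant line bundle, for the adjoint representation, on the flag variety of $\tau$. It is the square of the anticanonical bundle. A convolution variety embeds in the product of the Grassmannians of its partial convolutions, and the determinant bundles of these are ample. Therefore:

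(M5) If the rational numbers $a_\tau$ decrease strictly along the ordering, then $\sum a_\tau\delta_\tau$ extends to a $\Q$-line bundle on $\M^\spl$ which is ample over $\M$.

\subsection{Change of level}
For $K_p\subset K_\sL$, let $\sA_K$ be the normalization of $\sA$ in $X_K$. A smooth model maps properly and birationally to $\sA_K$, with connected fibers. Over $C$, the tube of a closed point of $\sA_{K,k}$ is connected \cite{Bos}. Its closure in the Berkovich space contains the Gauss point of each irreducible component through that point. The same holds after extending $C$.

\begin{lemma}\label{lem level}
Let $K'_p\subset K_p\subset K_\sL$ be open subgroups.
\begin{enumerate}
\item If $K'_p$ is normal in $K_p$, then the stabilizer in $K_p/K'_p$ of a point of $\sA_{K'}(k)$ lies in the image of $K_p\cap H^+(\Q_p)$.
\item If $K'_p\cap H^+(\Q_p)=K_p\cap H^+(\Q_p)$, then $\sA_{K'}\to\sA_K$ is \'etale.
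\item Suppose that (2) applies, or that $K_p'$ is normal of index prime to $p$. If $X_K$ has a smooth model over $\sA$, then so does $X_{K'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since tubes are connected, the stabilizer in (1) is the monodromy group of the level structure on a tube of $\sA_K$. By the Serre-Tate theorem this tube is open in a local Shimura variety for $G$. The Hodge cocharacter is central in $G/H^+$, so the local Shimura varieties of $G/H^+$ are discrete over $C$. Hence the monodromy is trivial in $(G/H^+)(\Q_p)$. This proves (1), and (2) follows by passing to a normal subgroup. The second case of (3) follows from Abhyankar's lemma and purity of the branch locus.
\end{proof}

\subsection{The Hodge-Tate period map}
Let $X_\infty$ be the inverse limit, over $K_p$, of the Berkovich generic fibers over $C$ of the $p$-adic completions of the $\sA_K$. It is compact, and carries the continuous $G(\Q_p)$-equivariant period map
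\[\pi_{\rm HT}:X_\infty\longrightarrow\Fl.\]
This map respects Newton stratifications \cite{CS,DHKZ}. It is surjective, since its image is closed and contains the dense basic stratum.

Assume that $H^+$ is quasi-split. Let $B\subset H^+$ be a Borel subgroup over $\Q_p$, and $x_0\in\Fl(C)$ its fixed point. The stabilizer of $x_0$ in $H^+(\Q_p)$ is $P(\Q_p)$ for a parabolic subgroup $P$, with unipotent radical $U$. By \cite{SW}, Theorem B, $p$-divisible groups over the integers of a complete algebraically closed field are equivalent to Tate modules with a Hodge-Tate filtration. So $x_0$ and a lattice of $\sL$ define a $p$-divisible group $\mathbb{X}$ over $\cO_C$.

\begin{lemma}\label{lem inertia}
Let $\xi\in X_\infty$ with $\pi_{\rm HT}(\xi)=x_0$. If $g\in K_\sL$ fixes $\xi$ and acts trivially on the residue field of its valuation, then $g\in U(\Q_p)$.
\end{lemma}
\begin{proof}
At a geometric point over $\xi$, the level structure identifies $A[p^\infty]$ with the base change of $\mathbb{X}$. An element of the decomposition group changes this identification by the automorphism $g$ of $\mathbb{X}$. If it lies in the inertia group, then $g$ acts trivially on $\mathbb{X}_k$. An endomorphism of $\mathbb{X}$ has the same characteristic polynomial on the Tate module and on the Dieudonn\'e module, as both compute degrees of isogenies. So the elements acting trivially on $\mathbb{X}_k$ are unipotent. They form a normal subgroup of the stabilizer of $x_0$ in $G(\Q_p)$, and hence lie in its unipotent radical.
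\end{proof}

\section{Purity of nearby cycles}

\begin{proposition}\label{prop special}
If $X_K$ has a smooth model $f:\sY\to\sA_\sL$, then $\sL$ is very special.
\end{proposition}
\begin{proof}
The map $f$ is finite \'etale and surjective on generic fibers. So the nearby cycles of $\ov\Q_\ell$ on $\sA$ are a direct summand of $Rf_{k,*}\ov\Q_\ell$, which is pure by Deligne's theorem. By (M1), the nearby cycles $\Psi$ on $\M$ are pure.

Nearby cycles commute with external products, smooth pullback and proper pushforward, and these operations preserve purity. Hence the nearby cycles of every convolution power of the constant sheaf are pure. By the geometric Satake equivalence, a high power has a summand $\mathrm{IC}_\lambda$ with $\lambda$ regular at every leg. Let $\M(\lambda)$ be the flat closure of its support, of relative dimension $e$. Then $\Psi_\lambda=R\Psi(\mathrm{IC}_\lambda)$ is pure and perverse, so it is geometrically semisimple.

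The sheaf $\mathcal{H}^{-e}(\Psi_\lambda)$ contains the constant sheaf of $\M(\lambda)_k$. By semisimplicity it is a direct sum indexed by the irreducible components of $\M(\lambda)_k$, and so each component contributes a global section. On the other hand, $H^{-e}(\M(\lambda)_k,\Psi_\lambda)$ is the group $IH^0$ of the generic fiber, of dimension one. Thus $\M(\lambda)_k$ is irreducible.

Let $j$ be an index carrying a leg, and let $\ov\lambda_j$ be the sum of the images of the dominant $\lambda_\tau$ in the Iwahori-Weyl group of that factor. It is regular. The orbits of the translations by $w\ov\lambda_j$, for $w$ in the finite Weyl group $W_0$, all lie in the special fiber and have full dimension \cite{Ric,Lev}. Two of them coincide only if they are conjugate under the Weyl group $W_J$ of the parahoric. So $W_J$ maps onto $W_0$. This says that $J_i$ is special over the maximal unramified extension.
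\end{proof}

\section{The level subgroup of a smooth model}

In this section and the next, $X_K$ has a smooth model $\sY\to\sA$.

\subsection{Local monodromy}

\begin{lemma}\label{lem purity}
Let $K'_p\subset K_p$ be open and normal, and $z\in\sA_{K',k}$. The irreducible components through $z$ are conjugate under the subgroup $\Gamma\subset K_p/K_p'$ generated by their inertia groups.
\end{lemma}
\begin{proof}
Let $\ov z$ be the image of $z$ in $\sA_{K'}/\Gamma$, and let $\sY'$ be the normalization of $\sY$ in $X_{K'}/\Gamma$. Near the fiber over $\ov z$, the map $\sY'\to\sY$ is \'etale in codimension one, hence \'etale by purity. So $\sY'_k$ is smooth along this fiber. The fiber is connected, and therefore meets only one component of $\sY'_k$. Thus only one component of $(\sA_{K'}/\Gamma)_k$ passes through $\ov z$.
\end{proof}

Choose a maximal torus in $B$. For a relative simple root $\alpha$, let $L_\alpha\subset G_{\Q_p}$ be the corresponding Levi subgroup of the preimage of $B$, enlarged by $\alpha$ and with the inactive factors replaced by maximal tori; its derived group is the rank one subgroup $H_\alpha\subset H^+$. We take the tori in the inactive factors to be elliptic. Call $\alpha$ \emph{non-compact} if $H_\alpha$ does not fix $x_0$. In that case put $\Fl_\alpha=H_{\alpha,C}\cdot x_0$. Let $\Omega\subset\Fl_\alpha$ be the open Newton stratum for $L_\alpha$, and let $\Fl^b\subset\Fl$ be the Newton stratum containing $\Omega$. Its Newton point is $\ov\mu-c\alpha^\vee$, where $\ov\mu$ is the Galois average of the Hodge cocharacter and $c>0$ is such that $\alpha$ vanishes on it. The centralizer of this point is generated by $\alpha$ and the compact simple roots orthogonal to $\alpha$. So the associated standard parabolic $Q\subset H^+$ stabilizes $\Fl_\alpha$.

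The following is an instance of the Hodge-Newton decomposition, cf.\ \cite{CFS}.

\begin{lemma}\label{lem HN}
Each $x\in\Fl^b$ lies in $g\Fl_\alpha$ for a unique $gQ\in(H^+/Q)(\Q_p)$, which depends continuously on $x$. The $\mu$-ordinary stratum of $\Fl$ is $H^+(\Q_p)x_0$, and it meets $\Fl_\alpha$ in $H_\alpha(\Q_p)x_0$.
\end{lemma}
\begin{proof}
Let $\mathcal{E}_x$ be the modification at $x$ of the trivial bundle on the Fargues-Fontaine curve. Its Harder-Narasimhan reduction has type $Q$, and its degree is the image of $\mu$. It induces a $Q$-reduction of the trivial bundle. The degree of the latter is the image of $\mu-w\mu$, where $w$ records the Schubert cell containing $x$. Since the trivial bundle is semistable, this degree is zero. So the cell is the closed one, and the reduction is constant, given by some $gQ$. This means $x\in g\Fl_\alpha$. Conversely, any such $g$ gives a reduction of $\mathcal{E}_x$ of Harder-Narasimhan degree, whence the uniqueness. The resulting map has closed graph and compact target, so it is continuous. The same argument with $P$ describes the $\mu$-ordinary stratum, and the last assertion follows from the Bruhat decomposition.
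\end{proof}

Let $K_\alpha$ be the closed subgroup generated by the groups $K_p\cap hU(\Q_p)h^{-1}$, $h\in H_\alpha(\Q_p)$. It lies in the product of $H_\alpha$ and the unipotent radical of $B$.

\begin{proposition}\label{prop transitive}
For every $B$ and every non-compact $\alpha$, the group $K_\alpha$ acts transitively on $H_\alpha(\Q_p)x_0$.
\end{proposition}
\begin{proof}
Consider the basic local Shimura variety of $L_\alpha$ at infinite level. The datum is quasi-split and Hodge-Newton irreducible. By \cite{GLX}, the group $H_\alpha(\Q_p)$ therefore preserves each geometric connected component. Map one component to the Rapoport-Zink tower of $G$, and then to $X_\infty$ by uniformization. We obtain a non-empty, connected, $H_\alpha(\Q_p)$-stable subset $T\subset\pi_{\rm HT}^{-1}(\Omega)$.

Fix an open normal subgroup $K'_p\subset K_p$, and let $\red:X_\infty\to\sA_{K',k}$ be the specialization map. The preimage of a closed set under $\red$ is open. Let $\Delta$ be the set of irreducible components meeting $\red(T)$. By a Gauss point of a component we mean any point of $X_\infty$ over its generic point. We first note:

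$(*)$ Let $D$ be a component through $\red(x)$. If $\pi_{\rm HT}(x)\in\Omega$, then $D$ has a Gauss point over $\Fl_\alpha$. If $\pi_{\rm HT}(x)$ is $\mu$-ordinary, then $D$ has a Gauss point over $\pi_{\rm HT}(x)$.

Indeed, after extending $C$ we may assume that $\red(x)$ is closed. Its tube at level $K'$ is connected and lies in one Newton stratum. So the continuous map to the finite set $K'_p\backslash(H^+/Q)(\Q_p)$ given by Lemma \ref{lem HN} is constant on it. The tube thus lies in the closed image of $\pi_{\rm HT}^{-1}(\Fl_\alpha)$, and so does its closure. The second case is the same with $P$ in place of $Q$.

The set $\pi_{\rm HT}(\ov T)\subset\Fl_\alpha$ is closed and $H_\alpha(\Q_p)$-stable. It meets the open cell around $x_0$, which a split torus contracts to $x_0$. Hence it contains $H_\alpha(\Q_p)x_0$. Let $x\in\ov T$ lie over $hx_0$, and let $D$ be a component through $\red(x)$. The open set $\red^{-1}(D)$ meets $T$, so $D\in\Delta$. By $(*)$, every point $hx_0$ is therefore the image of a Gauss point of a member of $\Delta$.

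The connected set $T$ is covered by the open sets $\red^{-1}(D)$ with $D\in\Delta$. So Lemma \ref{lem purity} shows that all members of $\Delta$ are conjugate under the group generated by their inertia groups. In particular they are all $\mu$-ordinary. By $(*)$ and Lemma \ref{lem HN}, each has a Gauss point over $H_\alpha(\Q_p)x_0$. By Lemma \ref{lem inertia} their inertia groups come from $K_\alpha$. We conclude that $H_\alpha(\Q_p)x_0\subset K'_pK_\alpha x_0$. Now shrink $K'_p$.
\end{proof}

\subsection{Group theory}
Assume from now on that $p\geq11$. We need three results on groups.

(G1) Let $q$ be a power of $p$. By \cite{LPS}, a maximal subgroup of $L_2(q)$, $U_3(q)$, $L_3(q)$, $PSp_4(q)$, $U_4(q)$ or $U_5(q)$ which is transitive on a class of maximal parabolic subgroups either has order prime to $p$, or is one of the following:
\begin{itemize}
\item $PSp_2(q^2).2\subset PSp_4(q)$, acting on lines;
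\item the stabilizer of a non-degenerate hyperplane in $U_4(q)$, acting on isotropic planes.
\end{itemize}
In both exceptional cases, the subgroup meets some maximal parabolic of the other class in a solvable group. In the first case take the Lagrangian given by an $\F_{q^2}$-line, and in the second an isotropic line in the hyperplane.

(G2) By \cite{Sei}, a quasi-simple group of Lie type of rank at least two in characteristic $p$ has no proper subgroup which is transitive on its Borel subgroups.

(G3) Let $I\subset J_i$ be a pro-$p$ Iwahori subgroup. Its Frattini quotient is the direct sum of the root spaces of the simple affine roots, cf.\ \cite{PrRa}. Indeed, the graded Lie algebra of $I$ at the barycenter of the alcove is a form of the positive part of a possibly twisted loop algebra. For simply connected groups and $p>3$, this is generated by its simple root spaces.

\begin{theorem}\label{thm level}
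For every active $i$ we have $J_i^\natural\subset K_p$.
\end{theorem}
\begin{proof}
Write $J=J_i$. Let $S\subset J$ be the projection of $K_p\cap H^+(\Q_p)$. A bar denotes the image in the finite reductive quotient. Since the vertex is special, every Borel subgroup of $\ov J^\natural$ is the reduction of one of $H_i$, and the simple roots correspond.

\emph{Step 1: $\ov S\supset\ov J^\natural$.} For a parabolic subgroup $R\subset\ov J^\natural$, let $R^\natural$ be the subgroup generated by its $p$-elements. Let $\Gamma_R$ be the image of $\ov S\cap R^\natural$ in $R^\natural/O_p(R)$. Call a simple root $\beta$ \emph{full} if $\Gamma_R$ is the whole group for every $R$ of type $\{\beta\}$.

If $\alpha$ is non-compact, the image of $K_\alpha$ in the rank one quotient is generated by $p$-elements. It is transitive on Borel subgroups by Proposition \ref{prop transitive}. By (G1), $\alpha$ is full.

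Let $\alpha$ be full, let $\beta$ be adjacent to it, and let $R$ have type $\{\alpha,\beta\}$. In the rank two group $R^\natural/O_p(R)$, any two $\alpha$-adjacent Borel subgroups are conjugate under $\Gamma_R$. So $\Gamma_R$ is transitive on the parabolics of type $\{\beta\}$. It also meets every parabolic of type $\{\alpha\}$ in a non-solvable group of order divisible by $p$. By (G1) it is the whole group, and so $\beta$ is full. As the Dynkin diagram is connected, all simple roots are full. Then $\ov S\cap\ov J^\natural$ is transitive on Borel subgroups, and (G2) finishes the step.

\emph{Step 2: $S\supset J^\natural$.} Let $P_i=P\cap H_i$. Two $\alpha$-adjacent Borel subgroups of $H_i$ have the same image in $(H_i/P_i)(\Q_p)$ if $\alpha$ is compact. They have $S$-conjugate images otherwise, by Proposition \ref{prop transitive}. So $S$ is transitive on $(H_i/P_i)(\Q_p)=J/(J\cap P_i)$.

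The fiber of the reduction map through the base point is $I/(I\cap P_i)$. By Step 1, $S\cap I$ is a pro-$p$ Sylow subgroup of its stabilizer in $S$. It is thus transitive on this fiber, that is, $I=(S\cap I)(I\cap P_i)$. Let $a_0$ be the simple affine root not vanishing at our vertex. The projection of $I$ to the root space of $a_0$ kills $I\cap P_i$. Hence $S\cap I$ surjects onto this root space. By Step 1 it also surjects onto the sum of the other simple root spaces.

Let $\gamma^\vee$ be the coroot of the highest root of the reductive quotient, and let $\zeta$ generate $\F_p^\times$. By Step 1, the image of $S\cap I$ in the Frattini quotient is stable under $\gamma^\vee(\zeta)$. The weight of $\gamma^\vee$ is $-1$, $-2$ or $-4$ on $a_0$, and it is $0$, $1$ or $2$ on the other simple roots. Since $p\geq11$, these two sets of weights are disjoint modulo $p-1$. So the image is everything, by (G3). Thus $S\supset I$, and $S\supset J^\natural$.

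\emph{Step 3.} Let $\alpha$ be a non-compact root of $H_i$. The projections of $K_\alpha$ to the other factors are pro-$p$. So its elements of order prime to $p$ lie in $K_p\cap J^\natural$. This is a normal subgroup of $J^\natural$ by Step 2. Its image in the quasi-simple group $\ov J^\natural$ is not central, so it is everything. The quotient $J^\natural/(K_p\cap J^\natural)$ is then a $p$-group. It is trivial, because the torus of $\ov J^\natural$ has no coinvariants on the Frattini quotient of $I$.
\end{proof}

\section{Simultaneous resolutions of local models}

By Theorem \ref{thm level} and Lemma \ref{lem level}(1), the local monodromy of $\sA_K\to\sA$ is given by the spinor norms of the orthogonal factors. The deformation space of $A[p^\infty]$ is the product of those of its $i$-components. The spinor cover for $i$ is pulled back from the $i$-th factor. It splits if this factor is smooth, since an open polydisc has no non-trivial double cover. So near any point, $\sA_K\to\sA$ is a Galois cover of exponent at most two, \'etale in codimension one, to which each singular orthogonal factor contributes a degree at most two.

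\subsection{Hyperspecial and symplectic factors}

\begin{proposition}\label{prop symplectic}
If $i$ is not orthogonal, then $\M_\tau$ is smooth for every leg $\tau$ of $H_i$.
\end{proposition}
\begin{proof}
Let $j$ be the index of $\tau$. Choose $x\in\M(k)$ lying in the closed orbit of $\M_{j,k}$ and in the open cell of every other factor. Choose a point $z$ of $\sA_K$ corresponding to $x$. The cover is \'etale at $z$, so we may identify the strict henselizations of $\sA_K$ at $z$ and of $\M$ at $x$. Call this scheme $Z$. Then $\sY_Z\to Z$ is projective and is an isomorphism in codimension one. Moreover $H^2(\sY_z)=\mathcal{H}^2(\Psi)_x$.

We claim that $H^2(\M_k,\Psi)\to\mathcal{H}^2(\Psi)_x$ is surjective. We may take $x$ to be a torus-fixed point. Then it has an open neighborhood $N$ which is contracted to $x$ by a one-parameter group. The pure complex $\Psi$ is a sum of intersection complexes of Schubert varieties. As in \cite{KL}, the group $H^2(N,\Psi)=\mathcal{H}^2(\Psi)_x$ is pure of weight $2$. The third cohomology with supports in $\M_k\setminus N$ has weights at least $3$, and the claim follows.

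Now $H^2(\M_k,\Psi)$ is the second cohomology of the generic fiber, and is spanned by the $\delta_\tau$. These line bundles extend to the regular scheme $\sY_Z$. So a relatively ample line bundle is numerically equivalent on $\sY_z$ to some $D=\sum a_\tau\delta_\tau$. The $a_\tau$ solve a system of linear equations with integer coefficients, so we may take them rational. Then $D$ is ample on $\sY_Z$. After a small perturbation the $a_\tau$ are distinct. By (M5), $D$ is also ample on $\M^\spl_Z$ for a suitable ordering.

Both schemes are normal and isomorphic to $Z$ in codimension one. So both are $\mathrm{Proj}\bigoplus_n\cO_Z(nD)$, and $\M^\spl$ is smooth over $x$. The non-smooth locus of $\M_j^\spl$ is closed and invariant. If it were non-empty, its image would contain the closed orbit. Hence $\M_j^\spl$ is smooth, and so is $\M_\tau$.
\end{proof}

\subsection{Charts for orthogonal factors}\label{subsec charts}
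Let $H'_i=\SU_{2m+1}$ be orthogonal, and let $\tau$ be a leg of signature $(r,2m+1-r)$ or its reverse, with $1\leq r\leq m$. By \cite{Pap}, section 4, a chart of $\M_\tau$ meeting all orbits is the flat closure of
\[\{X=X^t,\quad X^2=tX,\quad \operatorname{rank}X=r\}.\]
Here $X$ is an endomorphism of a unimodular quadratic module of rank $2m+1$, and $t\neq0$ lies in the maximal ideal of $\cO_L$. We may assume that $t$ is a square.

Schubert cells are indexed by $\lambda\in\Z^m$ with $\lambda_1\geq\cdots\geq\lambda_m\geq0$, ordered by partial sums. The locus $\operatorname{rank}X=s$ in the special fiber is the cell $\omega_s=e_1+\cdots+e_s$. Let $X_0$ be a point of it, and let $E$ lift a complement to $\ker X_0$. For $X$ near $X_0$, the module $E+XE$ is a non-degenerate $X$-stable summand of rank $2s$. Restriction of $X$ to its orthogonal complement is a smooth map to the chart for $(m-s,r-s)$.

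In particular, along the cell $\omega_{r-1}$ the scheme $\M_\tau$ is smooth over
\[N_c=\{X=uu^t\mid (u,u)=t\}=\widetilde N_c/\{\pm1\},\qquad \widetilde N_c=\{u\in\mathbb{A}^{2c+1}\mid(u,u)=t\},\]
where $c=m-r+1$. We call a point of $\M^\spl$ \emph{mild} if each of its legs is either smooth or of this form.

\subsection{Volumes}
Let $z\in\sA_K(k)$ correspond to $x\in\M(k)$. Enlarge $L$ so that both points, and the identification of the henselizations of $\sA$ and $\M$, are defined over $\cO_L$. Let $Z$ be the henselization of $\sA_K$ at $z$, and $Z^\spl$ the normalized pullback of $\M^\spl$ to $Z$.

The inverse of the determinant bundle extends the square of the canonical bundle from the smooth locus of $\M$. Choose a generator $\eta$ at $x$. It remains a generator on $\sY_Z$ and on the smooth locus of $Z^\spl$. Let $L'|L$ be finite, with residue field $\F_q$. We define volumes by integrating $q^d|\eta|^{1/2}$. By Weil's formula, the volume of $Z(\cO_{L'})$ is $\#\sY_z(\F_q)$. Hence:
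\begin{equation}\label{eq constant}
\text{the volume of $Z(\cO_{L'})$ is unchanged by totally ramified extensions of $L'$.}
\end{equation}

We compute the same volume on $Z^\spl$. An $\cO_{L'}$-point of $N_c$ has the form $X=\xi uu^t$, for a well-defined class $\xi\in L'^\times/L'^{\times2}$. Let $V_\xi$ be the volume of the points of class $\xi$ which reduce to the vertex. Let $\nu$ be the valuation of $t$ in $L'$, an even integer. Write $X=\varpi^aX_0$, with $\varpi$ a uniformizer, $X_0$ primitive and $1\leq a\leq\nu$. The equation for $X_0$ is smooth. The scaling contributes a factor $y^a$, where $y=q^{-(2c-1)/2}$. When $a$ has the parity of the valuation of $\xi$, the number of possible reductions of $X_0$ is
\[\tfrac12(q^{2c}-1)\quad\text{for }a<\nu,\qquad\tfrac12(q^{2c}\pm q^c)\quad\text{for }a=\nu.\]
The sign is $+$ for the unit class for which the quadric $\xi(u,u)=t$ is split; we call this class \emph{split}. Summing gives $V_\xi=a_\xi+b_\xi y^\nu$, with $a_\xi$ and $b_\xi$ independent of $\nu$. For the two unit classes and the two classes of odd valuation,
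\begin{equation}\label{eq b}
b_\pm=\frac12\Big(1\pm q^c-\frac{q^{2c}-1}{q^{2c-1}-1}\Big),\qquad b_{\rm odd}=-\frac{(q^{2c}-1)\,y}{2(1-y^2)}.
\end{equation}

Consider an $\F_q$-point of $Z^\spl$ over a mild point with $s$ singular legs. The product of the $\widetilde N_c$ is a complete intersection, smooth outside codimension three. By Grothendieck's purity theorem, $Z^\spl$ is therefore locally an unramified twist of a smooth scheme over $(\prod\widetilde N_c)/\Gamma$, for a subgroup $\Gamma\subset\{\pm1\}^s$. The contribution of the point to the volume is
\begin{equation}\label{eq local}
\frac{2^s}{\#\Gamma}\sum_{\xi\in\xi_0H^1(L',\Gamma)}V_{\xi_1}\cdots V_{\xi_s},
\end{equation}
where $\xi_0$ is the tuple of unit classes describing the twist.

\begin{lemma}\label{lem split}
Suppose that all points of $\M^\spl$ over $x$ are mild, with $c=1$ at every singular leg. Then at every $\F_q$-point of $Z^\spl$ over $z$, the group $\Gamma$ is trivial and every entry of $\xi_0$ is split.
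\end{lemma}
\begin{proof}
For $c=1$ we have $b_+=0$, while $b_-$ and $b_{\rm odd}$ are negative. So for $\nu\geq4$ each $V_\xi$ is positive and non-decreasing in $\nu$, and it is strictly increasing unless $\xi$ is split. By \eqref{eq constant}, only the tuple of split classes can occur in \eqref{eq local}.
\end{proof}

\begin{proposition}\label{prop orthogonal}
If $i$ is orthogonal, then $m=1$, the factor $H_i$ has exactly one leg, and $J_i\not\subset K_p$.
\end{proposition}
\begin{proof}
Let $\lambda_j=\sum_\tau\omega_{r_\tau}$ index the open cell of $\M_{j,k}$. The part of $\M_{j,k}^\spl$ where the legs lie in the cells $\omega_{s_\tau}$ maps into the closure of the cell $\sum\omega_{s_\tau}$, and is an isomorphism over that cell. In each step we specify $x$ in one or two factors $j$ over $i$, and take it in the open cell of all others.

\emph{Step 1: every leg has $r=m$.} Suppose that a leg in the factor $j$ has $r<m$. Take $x$ in the cell $\lambda_j-e_r$. Comparing partial sums, we see that a point over $x$ has at most one singular leg $\tau$. This leg lies in $\omega_{r_\tau-1}$, and $r_\tau\geq r$. So all these points are mild. Those with $r_\tau=r$ form a finite non-empty set, and only they have $c=m-r+1\geq2$.

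Enlarge $L$ so that the points of $Z^\spl$ above this set are rational and their twists are split. For this value of $c$, the coefficient of $y^\nu$ in the total volume is a non-empty sum with a fixed number of terms. Each term is $2b_+$ or $b_++b_-+2b_{\rm odd}$. By \eqref{eq b}, the first is asymptotic to $q^c$ and the second to $-q^{c+1/2}$. So the coefficient is non-zero for large $q$, contradicting \eqref{eq constant}.

\emph{Step 2: there is only one leg.} If two legs lie in the same factor $j$, take $x$ in the cell $\lambda_j-2e_m$. If they lie in different factors $j$ and $j'$, take the cells $\lambda_j-e_m$ and $\lambda_{j'}-e_m$. The sum of the first $m-1$ coordinates has not dropped, so Lemma \ref{lem split} applies. Some point over $x$ has two singular legs. The cover has degree at most two, so $\Gamma\neq1$ there. This is a contradiction.

\emph{Step 3: $J_i\not\subset K_p$.} Apply Lemma \ref{lem split} along the cell $\omega_{m-1}$. It shows that the cover is ramified there, and split at every point over a finite field.

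\emph{Step 4: $m=1$.} Otherwise, consider an \'etale neighborhood of a point of the cell $\omega_{m-2}$. The transversal chart consists of symmetric $5\times5$ matrices. For an isotropic plane $\Pi$, its special fiber contains the affine space $\Sym^2\Pi$. Over this space the cover is branched exactly along the discriminant. After shrinking the neighborhood, it is given by a square root of the discriminant.

Let $X_0=w\,ee^t$ be an $\F_q$-point of rank one, and complete $e$ to a basis $e,f$ of $\Pi$. At $X_0+w'ff^t$, the coordinate in $N_1$ from subsection \ref{subsec charts} is $w'ff^t$, and the cover is $\sqrt{ww'}$. So the twist at $X_0$ is $\xi_0=w$. The quadratic space of this $N_1$ is $e^\perp/e$, whose discriminant does not depend on $e$. By Step 3, the class of $w$ modulo squares is then the same at all $\F_q$-points of the neighborhood. But $\sqrt w$ defines the cover $\Pi\to\Pi/\{\pm1\}$, which is geometrically irreducible near the vertex. This contradicts the Lang-Weil estimate.
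\end{proof}

\section{Picard modular surfaces}

\subsection{The spinor cover}
In this subsection $p$ is any odd prime. Let $i$ be orthogonal with $m=1$ and one leg. Let $F'|F_i$ be the ramified quadratic extension, $\pi$ a uniformizer with $\ov\pi=-\pi$, and $\kappa=\F_q$ the residue field, where $q=p^f$. Let $\theta$ be the character of $\mathrm{O}_3(\kappa)$ which sends $\mathrm{diag}(a,\pm1,a^{-1})$ to $a^{(q-1)/2}$. It extends the spinor norm. Through the level structures at $i$, it defines a double cover of the generic fiber.

Let $z\in\sA(k)$ be singular in the factor $i$. Let $D$ be the summand of its covariant Dieudonn\'e module belonging to the leg, after Morita equivalence. It is a self-dual hermitian lattice of rank three. A scalar multiple $\Phi$ of the $f$-th power of the Verschiebung is unitary, and $\Phi D$ is the corresponding point of the local model. Thus $\Phi D=D$. The invariants form a self-dual hermitian $\cO_{F'}$-lattice $\Lambda'$, and $\mathrm{U}(\Lambda')$ is the automorphism group of the polarized $i$-component of $A_z[p^\infty]$.

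The deformation space of this $i$-component is the completion of $N_1$ at its vertex. Recall that $\widetilde N_1$ has two small resolutions, both smooth over $\cO_L$. They come from the two rulings of the exceptional quadric in the blow-up of the ideal $(u,\sqrt t)$.

\begin{proposition}\label{prop spinor}
The normalization of the deformation space in the $\theta$-cover is the completion of $\widetilde N_1$. An element $\gamma\in\SU(\Lambda')$ exchanges its two small resolutions if and only if $\theta(\gamma)=-1$.
\end{proposition}
\begin{proof}
The special fiber of the deformation space is the cone of the $X=uu^t$, with $u\in(\Lambda'/\pi)\otimes_\kappa k$ isotropic. The lattice attached to $X$ is $(1+X/\pi)D$. So over the perfection of this cone we have $\Phi=(1+X/\pi)g\sigma^{-f}$, where $g$ is integral and is the identity at the closed point. Modulo $\pi$, the operator $\pi\Phi$ is
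\[v\longmapsto (u,gv^{1/q})\,u.\]
Over an algebraic closure of the function field, its non-zero fixed vectors form a $\kappa^\times$-torsor. They are $v=au$, where $a^{q-1}=(u^q,u)+\text{higher order terms}$. In particular the generic point is $\mu$-ordinary.

At the Gauss point, the $\theta$-cover is canonically the set of these $v$ modulo $\kappa^{\times2}$. Indeed, a level structure with Hodge-Tate flag $x_0$ identifies the $p$-divisible group with $\mathbb{X}$, and so transports a chosen fixed vector of $\mathbb{X}_k$ to some $v$. Changing it by an element with diagonal part $\mathrm{diag}(b,\pm1,b^{-1})$ modulo $\pi$ multiplies $v$ by a Galois conjugate of $b^{\pm1}$. This follows by comparing characteristic polynomials, as in Lemma \ref{lem inertia}. The class of this factor is given by $\theta$. The identification is compatible with isomorphisms of polarized $p$-divisible groups, hence with $\gamma$.

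Identify $\Lambda'/\pi$ with the symmetric square of a plane over $\kappa$, and write $u=s^2$. Then $(u^q,u)=c_0^2(s\wedge s^q)^2$ for a constant $c_0\in k^\times$. At the valuation given by the order of vanishing at the vertex, the leading term of
\[a^{(q-1)/2}\big/\,c_0(s\wedge s^q)\]
is a sign $\epsilon(u,v)$. It changes when $v$ is multiplied by a non-square. When $u$ is replaced by $-u$, it is multiplied by $(-1)^{(q-1)/2}(-1)^{(q+1)/2}=-1$. So the condition $\epsilon=1$ identifies the $\theta$-cover with the choice of $u$, at this valuation. The cover is therefore non-trivial. The only non-trivial double cover of the smooth locus of the completed $N_1$ is $\widetilde N_1$. This proves the first assertion.

Lift the reduction of $\gamma$ to $\tilde\gamma\in\mathrm{GL}_2(\kappa)$. It acts on $s$ by $\tilde\gamma/\sqrt{\det\tilde\gamma}$, and so multiplies $s\wedge s^q$ by $(\det\tilde\gamma)^{(1-q)/2}=\theta(\gamma)$. Thus $\epsilon(\gamma u,\gamma v)=\theta(\gamma)\epsilon(u,v)$. To first order, $\gamma$ therefore acts on the $\theta$-cover by $u\mapsto\theta(\gamma)\gamma u$, an isometry of determinant $\theta(\gamma)$. It preserves the Jacobian ideal $(u)$ and fixes $\sqrt t$. So it exchanges the rulings of the exceptional quadric exactly when $\theta(\gamma)=-1$.
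\end{proof}

\subsection{A global obstruction}

\begin{proposition}\label{prop global}
Let $p\geq 11$. If $X_K$ has a smooth model and some active $i$ is orthogonal, then the leg of $H_i$ is the only leg of $G$. In particular $d=2$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm level} and Lemma \ref{lem level}(3), we may replace $K_p$ by the product of $\prod J_{i'}^\natural$ and a small principal congruence subgroup. Over geometric connected components, $\sA_K\to\sA$ is then a fiber product of covers defined by level structures on the individual components of $A[p^\infty]$.

Let $Z\subset\sA_{K,k}$ be the locus which is singular in the factor $i$ and lies in the open cell of the other factors. Along $Z$, the scheme $\sA_K$ is smooth over $\widetilde N_1$. The two small resolutions form an \'etale double cover of $Z$, and $\sY$ provides a section of it. By Proposition \ref{prop spinor}, this cover is obtained from the $\mathrm{U}(\Lambda')$-torsor of trivializations of the $i$-component of $A[p^\infty]$, through a character which is non-trivial on $\SU(\Lambda')$. Suppose that there is another leg. We will show that the geometric monodromy of this torsor contains $\SU(\Lambda')$, which is a contradiction.

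On $Z$, the Hodge filtration at $i$ is the one prescribed by the local model for the definite signature. So the image of $Z$ in $\sA_k$ is also an open subset of the special fiber of a second flat PEL moduli space $\sA'$. The latter is obtained by making the signature definite at the leg of $i$. It is proper, because it has a definite place, and it has positive relative dimension. Its level structures at $i$ are the trivializations above.

The covers coming from the other factors are the same for $\sA$ and $\sA'$ on this open set. For an inactive factor they are given by trivializations of its $p$-divisible group. For an orthogonal factor they are given by the vectors $v$ in the proof of Proposition \ref{prop spinor}. The remaining factors contribute nothing.

Take these levels at the other factors, and any level at $i$. The normalized model $\sA'_{K'}$ is proper, and its special fiber is reduced and locally irreducible. So the irreducible components of its special fiber correspond to the geometric connected components of its generic fiber. By strong approximation, $\SU(\Lambda')$ preserves each of the latter. This proves the assertion on monodromy.
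\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
Suppose that $X_K$ has a smooth model and $p\geq11$. Then $\sL$ is very special by Proposition \ref{prop special}, and $K_p\supset\prod J_i^\natural$ by Theorem \ref{thm level}. If no active factor is orthogonal, then Proposition \ref{prop symplectic} and (M4) give case (1). Otherwise Propositions \ref{prop orthogonal} and \ref{prop global} give case (2).

Conversely, let $p$ be odd and assume (1) or (2). The group $K_p$ normalizes $K_p\cap H^+(\Q_p)$, so it fixes the unique vertex fixed by that subgroup. We can therefore choose a very special $\sL$ with this vertex and with $K_p\subset K_\sL$.

In case (1), $\sA^\spl$ is smooth by (M3) and (M4), and $\sA_K\to\sA$ is \'etale by Lemma \ref{lem level}. So $\sA^\spl\times_\sA\sA_K$ is a smooth model.

In case (2), $\sA$ has finitely many non-smooth points. By Lemma \ref{lem level}(1), the cover $\sA_K\to\sA$ is locally the $\theta$-cover. It is therefore \'etale over the smooth locus. By Proposition \ref{prop spinor}, the remaining points of $\sA_K$ have \'etale neighborhoods isomorphic to those of the vertex of $\widetilde N_1$. Choosing a small resolution at each of them gives a smooth model. \qed

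\section{Application to arbitrary smooth projective models}

The first lemma is a mixed characteristic variant of an argument of Wi\'sniewski \cite{Wis}.

\begin{lemma}\label{lem nef}
Let $\sY$ be smooth and projective over $\cO_L$. Suppose that its geometric generic fiber has ample canonical bundle and contains no rational curve. Then the canonical bundle of $Y=\sY_k$ is nef.
\end{lemma}
\begin{proof}
Let $d=\dim Y$, and let $\mathcal{N}$ be ample on $\sY$. If $K_Y$ is not nef, then by Mori's theorem there is a rational curve $R$ with $K_Y\cdot R<0$. Choose one of minimal $\mathcal{N}$-degree. Its deformations in $\sY$ form a family $V$ of dimension at least $-K_Y\cdot R+(d+1)-3\geq d-1$ (\cite{Kol}, II.1). They all lie in $Y$. By minimality they do not break, so $V$ is proper. Let $\mathcal{C}\to V$ be the universal $\mathbb{P}^1$-bundle. By bend and break, $\mathcal{C}\times_V\mathcal{C}\to Y\times Y$ is generically finite onto its image. The image has dimension greater than $d$. Its class is thus a non-zero endomorphism of $H^*(Y,\Q_\ell)$ of negative degree.

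Choose positive integers $a,b$ such that $\mathcal{H}=a\mathcal{N}+bK_Y$ has degree zero on $R$. The pullback of $\mathcal{H}$ to $\mathcal{C}$ comes from $V$, so our endomorphism commutes with $c_1(\mathcal{H})$. But $\mathcal{H}$ is ample on the generic fiber, and so satisfies the hard Lefschetz theorem on $H^*(Y,\Q_\ell)$. By the representation theory of $\mathfrak{sl}_2$, no non-zero endomorphism of negative degree commutes with it.
\end{proof}

\begin{theorem}\label{thm dominate}
Let $X_K$ be proper, and let $K_p\subset K_\sL$ with $\sL$ very special. Then every smooth projective $\cO_L$-scheme $\sY$ with generic fiber $X_{K,L}$ maps to $\sA_K$, and so is a smooth model.
\end{theorem}
\begin{proof}
The scheme $\sA$ is proper, cf.\ \cite{Lan}. Each connected component of $X_\infty$ is compact and stable under $H^+(\Q_p)$. As in Proposition \ref{prop transitive}, it contains a $\mu$-ordinary point. Since $\sA_k$ is normal, all generic points of $\sA_k$, and hence of $\sA_{K,k}$, are $\mu$-ordinary.

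Let $\xi$ be a generic point of $\sA_{K,k}$, and $y$ its center on $\sY$. The $\ell$-adic Tate module is unramified at the generic points of $\sY_k$, so it extends to $\sY$ by purity. The Tate module of $A_\xi$ therefore comes from $k(y)$. By the Lang-N\'eron theorem, $A_\xi$ is geometrically isogenous to an abelian variety $A'$ defined over $\ov{k(y)}$. The $p$-part of the kernel of $A'\to A_\xi$ is the kernel of a map $A'[p^\infty]\to\mathbb{X}_k$, and such maps are defined over $\ov{k(y)}$. So $A_\xi$, with its additional structure, is defined over $\ov{k(y)}$. Hence $k(y)$ has transcendence degree $d$, and $y$ is a generic point of $\sY_k$. Thus $\sY$ and $\sA_K$ are isomorphic in codimension one.

Let $\omega$ be the ample Hodge line bundle on $\sA_K$, and let $\omega'$ be its transform on $\sY$. Since $G^{\rm der}$ is $\Q$-simple, $\omega$ is numerically a positive multiple of the canonical bundle on the generic fiber. So $\omega'$ is nef by Lemma \ref{lem nef}. On the normalized graph of the birational map, the difference of the pullbacks of $\omega$ and $\omega'$ is exceptional over both sides. The negativity lemma, applied to both projections, shows that it is zero. The ample bundle $\omega$ is then trivial on the fibers of the projection to $\sY$. So this projection is an isomorphism.
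\end{proof}

\begin{corollary}\label{cor NOS}
Let $p\geq11$. Let $X_K$ be a proper unitary Shimura variety with $G_{\Q_p}$ tamely ramified, and let $K_p=K_\sL$ with $\sL$ very special. Suppose that some ramified unitary factor has a leg of signature $(r,s)$ with $r,s\geq2$. Then inertia at $p$ acts on $H^*(X_{K,\ov\Q_p},\Q_\ell)$ through a finite quotient, but $X_K$ has no smooth projective model over any $\cO_L$.
\end{corollary}
\begin{proof}
At a very special vertex, inertia acts on the nearby cycles through a finite quotient (\cite{PZ}, section 10). This gives the first assertion, by proper base change. The second follows from Theorems \ref{thm dominate} and \ref{thm main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Arz} K. Arzdorf, \emph{On local models with special parahoric level structure}, Michigan Math. J. 58 (2009).
\bibitem{Bat} V. Batyrev, \emph{Birational Calabi-Yau $n$-folds have equal Betti numbers}, in: New trends in algebraic geometry, Cambridge Univ. Press, 1999.
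\bibitem{BH} S. Bijakowski and V. Hernandez, \emph{On the geometry of the Pappas-Rapoport models for PEL Shimura varieties}, arXiv:2010.16329.
\bibitem{Bos} S. Bosch, \emph{Eine bemerkenswerte Eigenschaft der formellen Fasern affinoider R\"aume}, Math. Ann. 229 (1977).
\bibitem{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{CFS} M. Chen, L. Fargues and X. Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. 9 (2021).
\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem{GLX} I. Gleason, D. G. Lim and Y. Xu, \emph{The connected components of affine Deligne-Lusztig varieties}, arXiv:2208.07195.
\bibitem{HR} T. Haines and T. Richarz, \emph{The test function conjecture for local models of Weil-restricted groups}, Compos. Math. 156 (2020).
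\bibitem{HPR} X. He, G. Pappas and M. Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. 7 (2020).
\bibitem{HZ} X. He and R. Zhou, \emph{On the connected components of affine Deligne-Lusztig varieties}, Duke Math. J. 169 (2020).
\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Schubert varieties and Poincar\'e duality}, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{KMS} M. Kisin, K. Madapusi Pera and S. W. Shin, \emph{Honda-Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).
\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).
\bibitem{Lan} K.-W. Lan, \emph{Elevators for degenerations of PEL structures}, Math. Res. Lett. 18 (2011).
\bibitem{Lev} B. Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. 152 (2016).
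\bibitem{LPS} M. Liebeck, C. Praeger and J. Saxl, \emph{The maximal factorizations of the finite simple groups and their automorphism groups}, Mem. Amer. Math. Soc. 86 (1990).
\bibitem{Pap} G. Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000).
\bibitem{PR05} G. Pappas and M. Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. 127 (2005).
\bibitem{PR09} G. Pappas and M. Rapoport, \emph{Local models in the ramified case III. Unitary groups}, J. Inst. Math. Jussieu 8 (2009).
\bibitem{PR26} G. Pappas and M. Rapoport, \emph{Toric schemes and integral models for Shimura varieties with $\Gamma_1(p)$-type level}, arXiv:2602.23245.
\bibitem{PZ} G. Pappas and X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).
\bibitem{PrRa} G. Prasad and M. S. Raghunathan, \emph{Topological central extensions of semi-simple groups over local fields}, Ann. of Math. 119 (1984).
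\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem{Ric} T. Richarz, \emph{Affine Grassmannians and geometric Satake equivalences}, Int. Math. Res. Not. (2016).
\bibitem{SW} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem{Sei} G. Seitz, \emph{Flag-transitive subgroups of Chevalley groups}, Ann. of Math. 97 (1973).
\bibitem{SZ} X. Shen and Y. Zheng, \emph{$F$-zips with additional structure on splitting models of Shimura varieties}, arXiv preprint, 2022.
\bibitem{Wis} J. Wi\'sniewski, \emph{On deformation of nef values}, Duke Math. J. 64 (1991).
\bibitem{YZZ} J. Yang, I. Zachos and Z. Zhao, \emph{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.
\bibitem{Zhu} X. Zhu, \emph{The geometric Satake correspondence for ramified groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
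\end{thebibliography}

\end{document}
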